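\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathbb{T}}

\title[Symplectic Levi-flat hypersurfaces]{On hypersurfaces in the complex projective plane that are foliated by symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed hypersurfaces in $\CP^2$ which carry smooth foliations with dense symplectic leaves. Each is Levi-flat for an almost complex structure compatible with the Fubini--Study form. Thus the conjectured non-existence of Levi-flat hypersurfaces and of exceptional minimal sets in $\CP^2$ fails in the almost complex setting, and cannot be proved by symplectic methods alone.

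The examples are graph manifolds and the foliations are horizontal on each Seifert piece. A calculation of the Euler class of the normal bundle of the characteristic flow converts the Milnor--Wood inequality into a condition on a relative Chern number, which we satisfy using two plane curves with a high order of contact. We determine the order of the Euler class in these examples, and use gauge theory to show that no example has contact type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A well-known problem in complex geometry asks whether $\CP^2$ contains a closed Levi-flat hypersurface. This is a smooth real hypersurface $M$ for which the plane field $TM\cap JTM$ is integrable, so that $M$ is foliated by complex curves. The problem grew out of the search for an exceptional minimal set, that is, a compact lamination of $\CP^2$ by complex curves which contains no closed curve \cite{CLS88,Cer93,Ghy99}. Neither object is expected to exist. For $n\geq 3$, closed Levi-flat hypersurfaces in $\CP^n$ were ruled out by Lins Neto in the real analytic case \cite{LN99} and by Siu in the smooth case \cite{Siu00}. To our knowledge the case $n=2$ is still open, though other algebraic surfaces contain many examples \cite{DD16}.

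Since the work of Gromov \cite{Gro85}, much of the geometry of plane curves has been known to persist when the complex structure is replaced by any almost complex structure compatible with the Fubini--Study form. One may therefore hope that the absence of Levi-flat hypersurfaces is a fact of symplectic topology. A hypersurface is Levi-flat for some compatible almost complex structure precisely when it has a foliation whose leaves are symplectic surfaces (Lemma \ref{lem: normal bundle}). We call such a foliation \emph{symplectic}, and are led to the symplectic form of the Levi-flat problem.

\begin{question}
\label{que: main}
Is there a closed hypersurface in $\CP^2$ which admits a symplectic foliation?
\end{question}

There are good reasons to expect the answer to be no. Such a foliation would have no closed leaf. Both sides of the hypersurface would be weakly convex, by the theorem of Eliashberg and Thurston \cite{ET98}. There is no example in $\R^4$, and none of contact type in $\CP^2$ (Proposition \ref{prop: obstructions}). The closest existence results we know of do not decide the matter. Akbulut and Matveyev split $\CP^2$ into two Stein domains, but their Stein structures are unrelated to the ambient symplectic form \cite{AM98}. Deroin realises abstract laminations in projective spaces of higher dimension \cite{Der08}. In this article we show that the answer to Question \ref{que: main} is yes.

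\subsection{Hypersurfaces in the projective plane}

{\bf Convention}: Hypersurfaces are closed, connected and co-oriented. Hypersurfaces, foliations and almost complex structures are $C^\infty$. A foliation is \emph{minimal} if each of its leaves is dense.

\begin{theorem}
\label{thm: main}
There are infinitely many pairwise non-homeomorphic graph manifolds which embed in $(\CP^2,\omega_{FS})$ as hypersurfaces admitting minimal symplectic foliations.
\end{theorem}

\begin{corollary}
\label{cor: levi-flat}
There is an almost complex structure $J$ on $\CP^2$, compatible with $\omega_{FS}$, for which $\CP^2$ contains a Levi-flat hypersurface with dense leaves. In particular, $\CP^2$ contains a compact lamination by $J$-holomorphic curves which has no closed leaf.
\end{corollary}

The corollary follows at once from Theorem \ref{thm: main} and Lemma \ref{lem: normal bundle}. We do not claim that $J$ is integrable, and the original problem is not settled here. What the corollary shows is that a proof of non-existence has to use a property of the complex structure which is not shared by all compatible almost complex structures.

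The construction is not special to the plane.

\begin{theorem}
\label{thm: projective}
Every smooth complex projective surface, equipped with any K\"ahler form, contains a hypersurface which admits a minimal symplectic foliation.
\end{theorem}

\subsection{The Euler class}

Our use of horizontal foliations is related to an idea of Boyer, Gordon, Hu and McCoy \cite{BGHM25}. The tangent bundle of a horizontal foliation on a Seifert manifold is the normal bundle of the fibration. Its Euler class can therefore be found without knowing the foliation, by an obstruction calculation relative to a family of tori, and then compared with the numerical criteria for a horizontal foliation to exist. They use this, along with a Floer-theoretic argument, to produce manifolds with taut foliations but none of Euler class zero.

A similar observation applies to the characteristic flow of a hypersurface. A foliation is symplectic exactly when it is transverse to this flow, and the Euler class of the normal bundle of the flow is the restriction of the ambient first Chern class. For the boundary of a tube around a closed symplectic surface $C$, the Milnor--Wood inequality then requires $c_1(C)\leq 0$, which never holds in $\CP^2$. The gauge-theoretic obstructions that come with a taut foliation show that this failure is not an accident.

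\begin{proposition}
\label{prop: obstructions}
Suppose that a hypersurface $M\subset\CP^2$ admits a symplectic foliation. Then
\begin{enumerate}
\item[\rm (1)] $M$ meets every projective line;
\item[\rm (2)] $M$ is not of contact type;
\item[\rm (3)] the characteristics of $M$ are not the fibres of a Seifert fibration.
\end{enumerate}
\end{proposition}

Part (1) is a standard consequence of McDuff's theorem \cite{McD90}, and part (2) adapts the uniruled cap argument of Li, Mak and Yasui \cite{LMY17}. For recent obstructions to a different kind of characteristic flow, namely oriented Anosov flows, see \cite{Bei26}.

The way around these obstructions is to use several Seifert pieces. We replace $C$ by a symplectic surface $E$ whose boundary lies on a thickened Lagrangian torus. The Milnor--Wood inequality becomes a condition on the \emph{relative} Chern number of $E$ (Corollary \ref{cor: chern}), and this number can be made negative. The same calculation determines the Euler class of the resulting foliation.

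\begin{theorem}
\label{thm: euler}
The Euler class of a symplectic foliation on a hypersurface in $\CP^2$ is a torsion class. It vanishes for infinitely many of the examples in Theorem \ref{thm: main}. On the other hand, for each $k\geq 9$ divisible by $3$ there is an example on which every symplectic foliation has Euler class of order $k^2-1$.
\end{theorem}

Assembling foliations on graph manifolds by matching slopes is a familiar technique \cite{BNR97,BC17}; see \cite{MZ26} for recent work on the slopes of foliations transverse to a given flow. The new point is that it can be carried out for the characteristic flow of a hypersurface in $\CP^2$. Our construction leaves the following question open.

\begin{question}
Can the almost complex structure in Corollary \ref{cor: levi-flat} be chosen arbitrarily $C^0$-close to the standard one?
\end{question}

\subsection*{Plan of the paper}
In \S\ref{sec: normal} we discuss the normal bundle of a characteristic flow, recall the Milnor--Wood criterion, and prove Proposition \ref{prop: obstructions}. In \S\ref{sec: polygons} we associate a hypersurface to a polygon and a symplectic surface, give a sufficient condition for it to have a symplectic foliation (Theorem \ref{thm: criterion}), and compute its Euler class. In \S\ref{sec: examples} we construct the surfaces and prove Theorems \ref{thm: main}, \ref{thm: euler} and \ref{thm: projective}.

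\section{The normal bundle of a characteristic flow}
\label{sec: normal}

\subsection{Symplectic foliations and their Euler classes}
Let $M$ be a hypersurface in a symplectic $4$-manifold $(X,\omega)$. The kernel of $\omega|_M$ is spanned by a vector field $R$, which generates the \emph{characteristic flow}. If $M$ is the boundary of $\{G\leq 0\}$, we take $R$ to be a positive multiple of the solution of $\iota_R\omega=-dG$. The normal bundle of the flow is $\nu_M=TM/\langle R\rangle$, oriented by $\omega$.

\begin{lemma}
\label{lem: normal bundle}
For a foliation $\F$ of $M$ by surfaces, the following are equivalent:
\begin{enumerate}
\item[\rm (1)] $\F$ is symplectic;
\item[\rm (2)] $\F$ is transverse to $R$;
\item[\rm (3)] $T\F=TM\cap JTM$ for some $\omega$-compatible almost complex structure $J$ on $X$.
\end{enumerate}
When they hold, $T\F\cong\nu_M$ and $e(\F)=c_1(X)|_M$.
\end{lemma}

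\begin{proof}
A plane in $TM$ is symplectic if and only if it does not contain the kernel of $\omega|_M$, so (1) and (2) are equivalent. Clearly (3) implies (1). If (1) holds, then $TX|_M=T\F\oplus T\F^{\omega}$. Choose a compatible complex structure on each summand. The sum extends to a compatible $J$ on $X$, because the space of compatible complex structures on a symplectic vector space is contractible. This gives (3). Finally, $R$ is a nowhere vanishing section of $T\F^\omega$, so $c_1(X)|_M=e(T\F)$.
\end{proof}

\begin{remark}
\label{rem: torsion}
A closed oriented surface in $M$ has self-intersection zero in $X$. If $X=\CP^2$, it is therefore null-homologous, and the restriction $H^2(\CP^2;\R)\to H^2(M;\R)$ vanishes. Hence $\omega|_M$ is exact, a symplectic foliation $\F$ has no closed leaf, and $e(\F)$ is torsion.
\end{remark}

\subsection{Horizontal foliations on circle bundles}
Let $\widetilde{PSL}_2(\R)$ act on $\R$, viewed as the universal cover of $\R P^1=\R/\Z$. We use the existence half of the Milnor--Wood inequality in the following form \cite{Woo71,EHN81}: \emph{if $g\geq1$ and $|\tau|<2g-1$, then translation by $\tau$ is a product of $g$ commutators in $\widetilde{PSL}_2(\R)$.}

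\begin{lemma}
\label{lem: MW}
Let $B$ be a compact, connected, oriented surface of genus $g\geq 1$ with boundary circles $\partial_1,\dots,\partial_n$, where $n\geq1$. Let $\varphi\in\R/\Z$ be a coordinate on each of them which runs against the boundary orientation. Let $P\to B$ be a principal circle bundle, trivialised near $\partial B$ with fibre coordinate $\vartheta\in\R/\Z$, and let $e$ be its relative Euler number. If $t_1,\dots,t_n$ are real numbers with
\[
\Bigl|\,e+\sum_i t_i\Bigr|<2g-1,
\]
then $P$ has a foliation transverse to the fibres which is given by $d\vartheta+t_i\,d\varphi=0$ near $\partial_i$.
\end{lemma}

\begin{proof}
Replacing $\vartheta$ by $\vartheta-e\varphi$ near $\partial_1$ yields a trivialisation which extends over $B$, and replaces $t_1$ by $t_1+e$. So we may suppose that $P=B\times\R/\Z$ and $e=0$. Put $\tau=\sum t_i$.

Cut $B$ along a circle into a genus $g$ surface $B'$ with one boundary component and a planar surface $B''$ containing $\partial B$. On $B''$ there is a closed $1$-form $\beta$ which equals $t_i\,d\varphi$ near $\partial_i$ and is a constant multiple of an angular form near $\partial B'$. The foliation $d\vartheta+\beta=0$ is transverse to the fibres, and its lifted holonomy around $\partial B'$ is translation by $\pm\tau$. Writing this translation as a product of $g$ commutators gives a representation $\pi_1(B')\to\widetilde{PSL}_2(\R)$ with the same boundary holonomy. Its suspension extends the foliation over $B'\times\R/\Z$.
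\end{proof}

The sum $e+\sum t_i$ is the analogue in this setting of the expression in the Camacho--Sad index formula \cite{CS82}.

\subsection{Proof of Proposition \ref{prop: obstructions}}
This subsection is not needed for the construction. We use four known results.
\begin{enumerate}
\item[(a)] A co-oriented foliation without sphere leaves on a closed oriented $3$-manifold is a $C^0$-limit of positive contact structures, and also of negative ones \cite{ET98}.
\item[(b)] A weakly convex boundary component of a compact symplectic $4$-manifold can be closed off by a symplectic cap, which may be chosen to contain a surface of positive self-intersection \cite{Eli04,Etn04,KM04}.
\item[(c)] A closed symplectic $4$-manifold containing a symplectic sphere of self-intersection $1$ has $b^+=1$ \cite{McD90}.
\item[(d)] A closed symplectic $4$-manifold $(Z,\omega_Z)$ with $b^+\geq 2$ has $c_1(Z)\cdot[\omega_Z]\leq 0$ \cite{Tau95}.
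\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop: obstructions}]
By (a) and Remark \ref{rem: torsion}, both sides of $M$ are weakly convex. If one of them contained a line, then capping it as in (b) would contradict (c). This proves (1).

Suppose that $\omega|_M=d\lambda$ for a contact form $\lambda$, and let $V$ be the concave side of $M$. The form $d(e^s\lambda)$ on $[-1,0]\times M$ is positive on the leaves in $\{-1\}\times M$, once $\lambda$-slices there are close enough to $\{0\}\times M$; in fact its restriction to each slice is a positive multiple of $d\lambda$. So by (a) the lower boundary is weakly convex. Capping it as in (b) gives a strong filling $(F,\omega_F)$ of $(M,\lambda)$ which contains a surface of positive self-intersection.

For $0<\varepsilon<1$, join $(F,\varepsilon\omega_F)$ to $(V,\omega)$ by a piece of the symplectisation of $M$. This gives a deformation family of symplectic forms $\omega_\varepsilon$ on a closed manifold $Z$. Let $\chi$ be a function which increases from $0$ to $1$ along the joining collar. Then $[\omega_\varepsilon]=[\Omega_V]+\varepsilon[\Omega_F]$, where
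\begin{itemize}
\item $\Omega_V$ equals $0$ on $F$, $d(\chi\lambda)$ on the collar, and $\omega$ on $V$;
\item $\Omega_F$ equals $\omega_F$ on $F$, $d((1-\chi)\lambda)$ on the collar, and $0$ on $V$.
\end{itemize}
Orienting $M$ by $\lambda\wedge d\lambda$, we have $[\Omega_V]^2=\int_V\omega^2+\int_M\lambda\wedge d\lambda>0$. Since $\Omega_V$ vanishes on $F$, it follows that $b^+(Z)\geq 2$. On the union of $V$ and the collar, $c_1(Z)$ is a positive multiple of $[\Omega_V]$, because $c_1(\CP^2)$ is a positive multiple of $[\omega]$. Hence $c_1(Z)\cdot[\Omega_V]>0$, and so $c_1(Z)\cdot[\omega_\varepsilon]>0$ for small $\varepsilon$. This contradicts (d) and proves (2).

If the characteristics form a Seifert fibration, then $\omega|_M$ is pulled back from an area form on the base orbifold. If the Euler number is non-zero, this form is the curvature of a multiple of a connection form, contrary to (2). If it is zero, $M$ contains a closed horizontal surface. This surface has positive area, contrary to Remark \ref{rem: torsion}.
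\end{proof}

\section{Hypersurfaces associated to polygons}
\label{sec: polygons}

\subsection{Notation}
\label{subsec: notation}
Let $\T=\R^2/\Z^2$. A \emph{toric chart} in $(X,\omega)$ is an open subset identified with $U\times\T$, where $U\subset\R^2$ is open and
\[
\omega=dx_1\wedge d\theta_1+dx_2\wedge d\theta_2 .
\]
Let $\Delta\subset U$ be a compact convex polygon whose edges have rational slopes. After translating the coordinates $x$, we assume that the origin is an interior point of $\Delta$.

Consider an edge of $\Delta$ with primitive outward normal $v\in\Z^2$. Complete $v$ to a basis $v,w$ of $\Z^2$, and define coordinates by
\[
h=\langle x,v\rangle,\qquad y=\langle x,w\rangle,\qquad \theta=\varphi v+\psi w .
\]
Then $\omega=dh\wedge d\varphi+dy\wedge d\psi$. The edge is $\{h=c,\ y_-\leq y\leq y_+\}$ for some $c>0$, and $y_+-y_-$ is its \emph{lattice length}. We also write $v$ for the vector field $\partial_\varphi$, which generates a free circle action.

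A compact, connected, embedded symplectic surface $E\subset X$ is \emph{attached to $\Delta$} if the following conditions hold.
\begin{enumerate}
\item $E\cap(\Delta\times\T)=\partial E$.
\item Each boundary circle of $E$ lies over an interior point of an edge of $\Delta$, and has a collar in $E$ which is invariant under the circle action of that edge.
\item At least one boundary circle lies over each edge.
\end{enumerate}
Let $g$ be the genus of $E$ and let $\partial_1,\dots,\partial_n$ be its boundary circles. We write $v_i$ and $c_i$ for the values of $v$ and $c$ on the edge below $\partial_i$. Let $\ell_i$ be the lattice length of that edge divided by the number of boundary circles over it, and set
\[
t_i=c_i/\ell_i>0 .
\]

We need coordinates near $\partial_i$. The function $h$ has no critical points on the collar of $\partial_i$, since the collar is symplectic and tangent to $v$. By (1), $h$ increases as we move into $E$. So for some $\delta>0$ the collar has the form
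\[
\{y=Y(h),\ \psi=\Psi(h),\ c_i\leq h\leq c_i+2\delta\}.
\]
Extend $Y$ and $\Psi$ smoothly to $h<c_i$, and put
\[
y'=y-Y(h),\qquad \psi'=\psi-\Psi(h),\qquad \varphi'=\varphi+Y'(h)\psi'-\Psi'(h)y'
\]
near the collar. Let $\rho=\pi(y'^2+\psi'^2)$ and let $\vartheta\in\R/\Z$ be the angle in the $(y',\psi')$-plane. A direct calculation gives
\begin{equation}
\label{eqn: collar}
\omega=dh\wedge d\varphi'+dy'\wedge d\psi'=dh\wedge d\varphi'+d\rho\wedge d\vartheta .
\end{equation}
In these coordinates $E=\{\rho=0\}$ and $v=\partial_{\varphi'}$. Note that $\varphi'$ runs against the boundary orientation of $E$.

The coordinates $(y',\psi')$ frame the normal bundle of $E$ near $\partial E$. Let $e(E)$ be the corresponding relative Euler number. The vector fields $\partial_{\theta_1},\partial_{\theta_2}$ span a Lagrangian subbundle, and so trivialise $TX$ as a complex bundle over the toric chart. Let $c_1(E)$ be the relative Chern number of $TX|_E$ for this trivialisation.

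\begin{lemma}
\label{lem: adjunction}
$c_1(E)=\chi(E)+e(E)=2-2g-n+e(E)$.
\end{lemma}

\begin{proof}
Along $\partial_i$, trivialise $TE$ by $v$ and the normal bundle by its framing. The resulting trivialisation of $\det TX$ is invariant under the circle action. So is the toric one, and hence the two are homotopic. The relative Euler number of $TE$ is $\chi(E)$ by the Poincar\'e--Hopf theorem.
\end{proof}

\subsection{A criterion for the existence of a symplectic foliation}

\begin{theorem}
\label{thm: criterion}
Let $E$ be attached to $\Delta$, and suppose that $g\geq 1$ and
\begin{equation}
\label{eqn: criterion}
\Bigl|\,e(E)+\sum_{i=1}^n t_i\Bigr|<2g-1 .
\end{equation}
Then $X$ contains a domain $W$, isotopic to a regular neighbourhood of $(\Delta\times\T)\cup E$, whose boundary $M$ admits a symplectic foliation. The manifold $M$ is a graph manifold with $b_1(M)\geq 2g$. If the coordinates of some vertex of $\Delta$ are rationally independent, the foliation is minimal.
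\end{theorem}

\begin{corollary}
\label{cor: chern}
The conclusion of Theorem \ref{thm: criterion} holds if $g\geq1$, $\sum t_i<1$, and
\[
3-4g-n\leq c_1(E)\leq -n .
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem: adjunction} the inequalities say that $1-2g\leq e(E)\leq 2g-2$. As $0<\sum t_i<1$, this gives (\ref{eqn: criterion}).
\end{proof}

\subsection{Proof of Theorem \ref{thm: criterion}}
The proof has four steps.

\medskip
\noindent{\bf (1) The hypersurface.}
By the symplectic neighbourhood theorem \cite{MS17}, applied relative to the collars, a neighbourhood of $E$ is modelled on a neighbourhood of the zero section in a Hermitian line bundle, with the form $\omega|_E+d(\rho\eta)$. Here $\rho$ is $\pi$ times the squared norm and $\eta$ is a connection form. Over the collars, $\eta=d\vartheta$ and the model agrees with (\ref{eqn: collar}). Rotation of the fibres is generated by a vector field $\partial_\vartheta$ with $\iota_{\partial_\vartheta}\omega=-d\rho$.

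Round off the vertices of $\Delta$ to obtain a smooth convex domain $\Delta'\subset\Delta$. We do this in small neighbourhoods of the vertices, away from the points below $\partial E$. Along the arc which replaces a vertex, the outward normal is a non-negative combination of the normals of the two adjacent edges.

For small $\rho_0>0$, consider the union of $\Delta'\times\T$ and the tube $\{\rho\leq\rho_0\}$ over $E$. Near $\partial_i$ this union is $\{h\leq c_i\}\cup\{\rho\leq\rho_0\}$, so it has a corner along $\{h=c_i,\ \rho=\rho_0\}$. Smooth the corner using an arc in the rectangle
\[
c_i\leq h\leq c_i+\delta,\qquad \rho_0\leq\rho\leq2\rho_0
\]
whose outward conormal is $a\,dh+a'd\rho$ with $a,a'\geq 0$. Call the resulting domain $W$, and let $M=\partial W$. The hypersurface $M$ is made of four kinds of region, on which the characteristic vector field is as follows.

\begin{center}
\renewcommand{\arraystretch}{1.3}
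\begin{tabular}{|l|l|l|}\hline
Region & Position & $R$\\ \hline\hline
corner & over a rounded arc with outward normal $(n_1,n_2)$ & $n_1\partial_{\theta_1}+n_2\partial_{\theta_2}$\\ \hline
face & over a straight part of an edge & $v=\partial_\varphi$\\ \hline
neck & over a smoothing arc in the $(h,\rho)$-plane & $a\,\partial_{\varphi'}+a'\partial_\vartheta$\\ \hline
tube & $\rho=\rho_0$ & $\partial_\vartheta$\\ \hline
\end{tabular}
\end{center}

Let $E_1$ be obtained from $E$ by deleting the collars $\{c_i\leq h<c_i+\delta\}$. Let $M_1\subset M$ be the circle bundle $\{\rho=\rho_0\}$ over $E_1$, and let $M_0$ be the closure of $M\setminus M_1$.

\medskip
\noindent{\bf (2) The foliation on $M_0$.}
We define a closed $1$-form $\alpha$ on a neighbourhood of $M_0$ in $M$, with $\alpha(R)>0$.

On the corner which replaces the vertex $p=(p_1,p_2)$, set
\[
\alpha=p_1\,d\theta_1+p_2\,d\theta_2 .
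\]
If $v$ is the normal of either edge through $p$, then $\alpha(v)=\langle p,v\rangle=c>0$. Since $R$ is a non-zero, non-negative combination of these two normals, $\alpha(R)>0$.

On the neck at $\partial_i$, and on the tube over its collar, set
\begin{equation}
\label{eqn: neck}
\alpha=c_i\,d\varphi'+\ell_i\,d\vartheta .
\end{equation}
Here $\alpha(R)=ac_i+a'\ell_i>0$.

It remains to extend $\alpha$ over the faces. Fix an edge $\{h=c,\ y_-\leq y\leq y_+\}$. In its coordinates, the forms chosen on the two adjacent corners are $c\,d\varphi+y_\pm\,d\psi$. Let $Q$ be the annulus $[y_-,y_+]\times\R/\Z$ with coordinates $(y,\psi)$. The circles $\partial_i$ over this edge determine points $q_i\in Q$, and on $\{h=c\}$ the difference $\varphi'-\varphi$ is a smooth function of $(y,\psi)$ near $q_i$. We look for a closed $1$-form $\beta$ on $Q\setminus\{q_i\}$ such that
\begin{align*}
\beta&=y_\pm\,d\psi &&\text{on the part of $Q$ near $y=y_\pm$ which was rounded off},\\
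\beta&=\ell_i\,d\vartheta+c\,d(\varphi'-\varphi) &&\text{on the punctured disk $0<\rho\leq 3\rho_0$ about $q_i$}.
\end{align*}
The only obstruction to extending these closed forms is Stokes' theorem. As $dy\wedge d\psi=d\rho\wedge d\vartheta$ near $q_i$, it requires
\[
y_+-y_-=\sum\ell_i ,
\]
the sum being over the circles above the edge. This holds by the definition of $\ell_i$. On the face we set $\alpha=c\,d\varphi+\beta$. This agrees with the earlier definitions where they overlap, and $\alpha(R)=\alpha(\partial_\varphi)=c>0$.

Thus $\ker\alpha$ defines a foliation near $M_0$ which is transverse to $R$.

\medskip
\noindent{\bf (3) The foliation on $M_1$.}
The characteristics in $M_1$ are the fibres of a circle bundle over $E_1$ of relative Euler number $e(E)$. By (\ref{eqn: neck}), the foliation already constructed is given by $d\vartheta+t_i\,d\varphi'=0$ near the $i$th boundary torus. By (\ref{eqn: criterion}) and Lemma \ref{lem: MW}, it extends over $M_1$ transversely to the fibres. We obtain a foliation $\F$ of $M$ transverse to $R$, which is symplectic by Lemma \ref{lem: normal bundle}.

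\medskip
\noindent{\bf (4) Minimality.}
Cut $M$ along $\partial M_1$ and along one torus $\{x\}\times\T$ in each corner. The pieces are $M_1$ and one further piece for each edge of $\Delta$. The piece belonging to an edge is invariant under the free circle action generated by $v$, and $\alpha(v)=c>0$ throughout it. So every piece is a circle bundle over a compact connected surface, with $\F$ transverse to its fibres. In particular $M$ is a graph manifold. Collapsing $M_0$ gives a map $M\to E_1/\partial E_1$, and loops in $E_1$ lift to $M_1$, so $b_1(M)\geq 2g$.

A leaf of a foliation transverse to the fibres of a circle bundle covers the base. Hence a leaf which meets a piece meets all of its boundary tori. Since $M$ is connected, every leaf of $\F$ meets every one of the cutting tori. Suppose that the coordinates of the vertex $p$ are rationally independent, and let $T$ be the cutting torus in its corner. Then $\F$ induces an irrational linear foliation on $T$, so the closure of any leaf contains $T$. This closure is a union of leaves and every leaf meets $T$, so it is all of $M$. \qed

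\subsection{The Euler class of the normal bundle}
As in \cite[\S 3]{BGHM25}, we compute the Euler class by finding a relative class which maps to it, together with the image of the coboundary homomorphism.

\begin{proposition}
\label{prop: order}
Let $M$ be as in Theorem \ref{thm: criterion}. Suppose that $S=v_1+\dots+v_n$ is non-zero, and let $m$ be the greatest common divisor of its coordinates. Then $e(\nu_M)\in H^2(M)$ has order $m/\gcd(m,c_1(E))$.
\end{proposition}

\begin{proof}
Up to homotopy, $W$ is obtained from $\T$ by attaching $E$ along curves in the classes $-v_i$. In the exact sequence
\[
H^1(\T)\longrightarrow H^2(W,\T)\longrightarrow H^2(W),
\]
the middle group is $H^2(E,\partial E)=\Z$. The first map is evaluation on $\pm S$, so its image is $m\Z$. The toric trivialisation lifts $c_1(X)|_W$ to the element $c_1(E)$ of the middle group. Therefore $c_1(X)|_W$ has order $m/\gcd(m,c_1(E))$.

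By Lemma \ref{lem: normal bundle}, it suffices to show that $H^2(W)\to H^2(M)$ is injective. By duality, its kernel is the image of $H_2(W)\to H_2(W,M)$. Since $S\neq0$, the boundary map $H_2(W,\T)\to H_1(\T)$ is injective, and so $H_2(W)$ is generated by the class of $\T$. This class is represented by a torus in $M$, so it vanishes in $H_2(W,M)$.
\end{proof}

\section{Examples from curves with a high order of contact}
\label{sec: examples}

\subsection{Surfaces attached to a triangle}
Let $(X,\omega)$ be a compact K\"ahler surface, and let $C_+$, $C_-$ and $\Lambda$ be smooth connected complex curves through a point $o$. We say that they form a \emph{tangent triple of order $b\geq 2$} if the following conditions hold.
\begin{enumerate}
\item $C_+$ and $C_-$ meet with multiplicity $b$ at $o$, and $\Lambda$ is transverse to both there.
\item All other singular points of $C_+\cup C_-\cup\Lambda$ are transverse double points.
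\item $C_-$ meets $C_+\cup\Lambda$ at some point other than $o$.
\end{enumerate}
Let $N$ be the number of double points in (2).

\begin{lemma}
\label{lem: triple}
Suppose that $X$ contains a tangent triple of order $b$, and let $r\in\{1,2\}$. Then there are a toric chart in $(X,\omega)$, a triangle $\Delta$, and a surface $E$ attached to $\Delta$, such that $\sum t_i<1$, some vertex of $\Delta$ has rationally independent coordinates, and
\begin{align*}
n&=r+2, & g&=g(C_+)+g(C_-)+g(\Lambda)+N-1,\\
S&=(1-r,\ b-1), & c_1(E)&=c_1(X)\cdot(C_++C_-+\Lambda)-b+r .
\end{align*}
\end{lemma}

\begin{proof}
{\it The chart.} Choose holomorphic coordinates $(z_1,z)$ at $o$ with $\Lambda=\{z_1=0\}$. The curves $C_\pm$ are graphs $z=f_\pm(z_1)$, and $f_--f_+=z_1^b\,u(z_1)$ with $u(0)\neq0$. Setting $z_2=(z-f_+(z_1))/u(z_1)$, we have
\[
\Lambda=\{z_1=0\},\qquad C_+=\{z_2=0\},\qquad C_-=\{z_2=z_1^b\}
\]
near $o$.

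We may assume that $\omega$ is a constant multiple of the flat form in these coordinates. Indeed, $\omega$ has a local potential $f$ with $f(o)=0$ and $f\geq 2\kappa(|z_1|^2+|z_2|^2)$ for some $\kappa>0$. Replace $f$ by a regularised maximum of $f$ and $\kappa(|z_1|^2+|z_2|^2)+\epsilon$, with $\epsilon>0$ small. This gives a cohomologous K\"ahler form which is flat near $o$. It is symplectomorphic to $\omega$ by Moser's theorem, and the three curves remain symplectic.

On a small polydisk about $o$ we then have $\omega=\sum dx_j\wedge d\theta_j$, where $x_j$ is a constant multiple of $|z_j|^2$ and $2\pi\theta_j=\arg z_j$. The complement of $\{z_1z_2=0\}$ in the polydisk is a toric chart.

{\it The triangle.} In the polydisk, $C_-$ is invariant under the circle action generated by $(1,b)$. It lies over a curve $\Gamma=\{x_2=\text{const}\cdot x_1^b\}$, along which $x_1+bx_2$ is increasing. Fix a point $q\in\Gamma$ close to, but different from, the origin, and let $h_0$ be the value of $x_1+bx_2$ at $q$. Let $\Delta$ be a small triangle in the open quadrant with outward normals
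\[
(-1,0),\qquad(0,-1),\qquad(1,b),
\]
whose hypotenuse has midpoint $q$. Then $\Delta\subset\{x_1+bx_2\leq h_0\}$.

{\it The surface.} Let $D\subset C_-$ be the disk about $o$ on which $x_1+bx_2\leq h_0$, and let $C_-^\circ$ be the closure of $C_-\setminus D$. Choose $r$ disjoint holomorphic disks of the form $\{z_2=\text{const},\ |z_1|\leq\text{const}\}$, lying over horizontal segments which run from the axis $x_1=0$ to interior points of the left edge of $\Delta$. Choose one disk of the form $\{z_1=\text{const},\ |z_2|\leq\text{const}\}$, lying over a vertical segment which runs from the axis $x_2=0$ to an interior point of the bottom edge.

These $r+1$ disks are pairwise disjoint. They lie in $\{x_1+bx_2<h_0\}$, and so they miss $C_-^\circ$. Each of the first $r$ meets $\Lambda$ once and misses $C_+$. The last meets $C_+$ once and misses $\Lambda$. Let $E_0$ be the union of the $r+1$ disks with $C_+$, $\Lambda$ and $C_-^\circ$. It is connected by condition (3), and it meets $\Delta\times\T$ exactly in its boundary. Its singularities are transverse double points of holomorphic curves: the $N$ points of condition (2), the point $o\in C_+\cap\Lambda$, and one point on each disk.

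Smoothing these double points gives an embedded symplectic surface $E$ \cite{Gom95}, which is attached to $\Delta$. It has $r$ boundary circles with $v_i=(-1,0)$, one with $v_i=(0,-1)$ and one with $v_i=(1,b)$. This gives $n$ and $S$. Since $E_0$ has $r+4$ components and $N+r+2$ double points, we also get the formula for $g$.

In the polydisk, the toric trivialisation of $\det TX$ is a constant multiple of $z_1z_2\,\partial_{z_1}\wedge\partial_{z_2}$. So the relative Chern number of a holomorphic disk there is the number of zeros of $z_1z_2$ on it. This is $1$ for each of the $r+1$ disks, and $1+b$ for $D$. Hence
\[
c_1(E)=c_1(X)\cdot(C_++C_-+\Lambda)-(1+b)+(r+1).
\]

{\it The origin.} We are still free to choose the interior point of $\Delta$ which is translated to the origin in \S\ref{subsec: notation}. If the left edge has lattice length $s$, then the hypotenuse has lattice length $s$ and the bottom edge has lattice length $bs$. For the bottom edge $c_i<s$, so $t_i<1/b\leq1/2$. All the other $t_i$ tend to zero as the chosen point approaches the top vertex. A generic point near that vertex therefore has the required properties.
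\end{proof}

\subsection{The projective plane}
For $k\geq 8$, consider the plane curves
\[
C_\pm=\{Z_1Z_2^{k-1}-Z_0^k\pm Z_1^k=0\},\qquad\Lambda=\{Z_0=0\},
\]
and the point $o=[0:0:1]$. The partial derivatives of the defining polynomials are $-kZ_0^{k-1}$, $Z_2^{k-1}\pm kZ_1^{k-1}$ and $(k-1)Z_1Z_2^{k-2}$. They have no common zero, so $C_\pm$ are smooth curves of genus $(k-1)(k-2)/2$.

Subtracting the two equations shows that $C_+\cap C_-=\{o\}$. By B\'ezout's theorem the multiplicity there is $k^2$. The line $\Lambda$ meets $C_\pm$ transversely, at $o$ and at the $k-1$ points $[0:\zeta:1]$ with $\zeta^{k-1}=\mp1$. Thus we have a tangent triple of order $b=k^2$ with $N=2k-2$.

Lemma \ref{lem: triple} provides surfaces $E_{k,r}$ of genus
\[
g=(k-1)(k-2)+2k-3=k^2-k-1 .
\]
Their other invariants are listed below; the column for $e(E)$ comes from Lemma \ref{lem: adjunction}.

\begin{center}
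\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|c|}\hline
 & $n$ & $c_1(E)$ & $e(E)$ & $S$\\ \hline\hline
$E_{k,1}$ & $3$ & $6k+4-k^2$ & $k^2+4k+3$ & $(0,\ k^2-1)$\\ \hline
$E_{k,2}$ & $4$ & $6k+5-k^2$ & $k^2+4k+5$ & $(-1,\ k^2-1)$\\ \hline
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem \ref{thm: main}]
For $k\geq 8$ we have $c_1(E_{k,r})\leq-11<-n$. Since $e(E_{k,r})>0$, we also have $c_1(E_{k,r})\geq 3-4g-n$. By Corollary \ref{cor: chern} and Lemma \ref{lem: triple}, we obtain graph manifolds $M_{k,r}\subset\CP^2$ with minimal symplectic foliations. As $b_1(M_{k,r})\geq 2(k^2-k-1)$, there are infinitely many homeomorphism types among them for each $r$.
\end{proof}

For instance, $E_{8,1}$ has genus $55$ and $e(E_{8,1})=99$, and (\ref{eqn: criterion}) is the inequality $99+\sum t_i<109$.

\begin{proof}[Proof of Theorem \ref{thm: euler}]
The first assertion is contained in Remark \ref{rem: torsion}. By Lemma \ref{lem: normal bundle}, every symplectic foliation on $M_{k,r}$ has the Euler class of the normal bundle, so we can apply Proposition \ref{prop: order}.

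For $r=2$ the vector $S$ is primitive, and the Euler class vanishes. For $r=1$ we have $m=k^2-1$ and $c_1(E)\equiv 3(2k+1)\pmod m$. The identity $(2k+1)(2k-1)-4(k^2-1)=3$ shows that $\gcd(m,2k+1)$ divides $3$. If $3$ divides $k$, then $m$ is coprime to $3$, and hence to $3(2k+1)$. The Euler class then has order $k^2-1$.
\end{proof}

\begin{remark}
The surface $E_{k,r}$ has positive area and negative Chern number, which is impossible for a closed surface in $\CP^2$. The degrees of the three curves contribute $6k+3$ to the Chern number, while deleting the disk $D$, whose area is as small as we like, removes $k^2+1$. The condition $S\neq0$ says that $E_{k,r}$ cannot be closed up inside $W$.
\end{remark}

\subsection{Other projective surfaces}

\begin{proof}[Proof of Theorem \ref{thm: projective}]
Let $H$ be a very ample class on $X$, and fix $k\geq1$ with $kH^2>c_1(X)\cdot H$. Choose smooth curves $C_+\in|kH|$ and $\Lambda\in|H|$ meeting transversely, and a point $o\in C_+\cap\Lambda$. Let $g_+$ be the genus of $C_+$ and let $s_+$ be a section which defines it. For large $d$, put
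\[
b=dkH^2-2g_+-1 .
\]
The line bundle $\mathcal O_{C_+}(dH-b\,o)$ has degree $2g_++1$ and so is very ample. It therefore has a section with simple zeros, none of which lies on $\Lambda$. This gives a section of $\mathcal O_{C_+}(dH)$ which vanishes to order exactly $b$ at $o$ and has only simple zeros elsewhere. By Serre vanishing, it extends to a section $s$ of $\mathcal O_X(dH)$.

Let $C_-$ be the zero set of $s+s_+s'$, where $s'$ is a generic section of $\mathcal O_X((d-k)H)$. By Bertini's theorem, $C_-$ is smooth and transverse to $\Lambda$ away from $C_+$. It is smooth and transverse to $C_+$ at the simple zeros. It is smooth at $o$ because the derivative $ds+s'\,ds_+$ is non-zero there for generic $s'(o)$. It is connected because it is ample. Hence $C_+,C_-,\Lambda$ is a tangent triple of order $b$.

Apply Lemma \ref{lem: triple} with $r=1$. As a function of $d$,
\[
c_1(E)=d\,\bigl(c_1(X)\cdot H-kH^2\bigr)+\text{const}
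\]
tends to $-\infty$ linearly, while $g\geq g(C_-)$ grows quadratically. So $3-4g-n\leq c_1(E)\leq-n$ for large $d$, and Corollary \ref{cor: chern} completes the proof.
\end{proof}

\end{document}
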